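\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\bY}{\partial_\infty Y}

\begin{document}

\title[Minimal discs with boundary at infinity]{Minimal discs with prescribed boundary at infinity in Gromov hyperbolic ${\rm CAT}(0)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the asymptotic Plateau problem for discs in arbitrary codimension: every Jordan curve in the sphere at infinity of a Hadamard manifold of pinched negative curvature bounds a complete, conformal, area minimizing disc. The same holds for doubling Jordan curves in the boundary of any proper, Gromov hyperbolic ${\rm CAT}(0)$-space. If the curve bounds a quasi-isometric plane then the disc is quasi-isometric.
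\end{abstract}

\maketitle

\section{Introduction}

The asymptotic Plateau problem asks whether a given submanifold of the sphere at infinity of a negatively curved space bounds a complete area minimizing surface. Anderson \cite{And82} solved it for smooth submanifolds in the boundary of hyperbolic space $\Hyp^n$. Solutions were later found by Bangert-Lang \cite{BL96} in Hadamard manifolds of pinched negative curvature, by Lang \cite{Lan03} in Gromov hyperbolic Hadamard manifolds of bounded geometry, and by Casteras-Holopainen-Ripoll \cite{CHR18} in certain manifolds of unbounded curvature. All these solutions are currents, and their topological type is not controlled.

In the classical form of the problem a Jordan curve is to be spanned by a disc. In $\Hyp^3$ this was achieved by Anderson \cite{And83a}, and for cocompact metrics on three-dimensional spaces by Gabai \cite{Gab97} and Soma \cite{Som04}, \cite{Som05}. Their methods are tied to codimension one. In higher codimension, Ripoll-Tomi \cite{RT17} constructed minimal discs in a class of Hadamard manifolds modelled on rotationally symmetric ones. That class allows very fast curvature growth, but it does not contain the general manifold of pinched negative curvature. To our knowledge the problem has remained open for such manifolds in dimension $n\geq 4$, and for arbitrary Jordan curves even in $\Hyp^n$.

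We settle this problem, and we do so in a setting which includes singular spaces. Let $D$ be the open unit disc in the plane.

\begin{thm}\label{thm:main}
Let $Y$ be a proper, Gromov hyperbolic ${\rm CAT}(0)$-space and let $\Gamma\subset\bY$ be a Jordan curve which is doubling with respect to a visual metric. Then there exists a conformal, area minimizing map $u\colon D\to Y$ which extends to a continuous map $\overline{D}\to Y\cup\bY$ taking $S^1$ homeomorphically onto $\Gamma$. The map $u$ is Lipschitz with respect to the hyperbolic metric on $D$.
\end{thm}

Here area minimizing means that the restriction of $u$ to each relatively compact round disc has least area among all Sobolev discs with the same boundary values, see Section~\ref{sec:discs}. The boundary behaviour forces $u$ to be proper, so the surface is complete.

A metric space is doubling if every ball can be covered by a bounded number of balls of half the radius. By \cite[Theorem 9.2]{BS00}, the whole of $\bY$ is doubling when $Y$ has bounded growth at some scale. This is the case if $Y$ has a cocompact isometry group, or if $Y$ is a Hadamard manifold with curvature bounded from below. In these spaces Theorem~\ref{thm:main} applies to every Jordan curve. In particular:

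\begin{cor}\label{cor:pinched}
Let $M$ be a Hadamard manifold of any dimension with $-b^2\leq K_M\leq -a^2<0$. Every Jordan curve in $\partial_\infty M$ bounds a proper, area minimizing, conformal, branched minimal immersion $D\to M$ which extends continuously to a homeomorphism from $S^1$ onto the curve.
\end{cor}

Benoist-Hulin \cite{BH21} showed that quasi-isometric maps between pinched Hadamard manifolds are at finite distance from harmonic maps, and Sidler-Wenger \cite{SW21} extended this to proper, Gromov hyperbolic ${\rm CAT}(0)$ targets. Our second result says that, for maps defined on $\Hyp^2$, the harmonic map can be made conformal and area minimizing by a change of parameter. It requires no growth assumption on $Y$.

\begin{thm}\label{thm:qi}
Let $Y$ be a proper, $\delta$-hyperbolic ${\rm CAT}(0)$-space and let $f\colon\Hyp^2\to Y$ be $(L_0,c_0)$-quasi-isometric. Then there exist a conformal, area minimizing map $u\colon\Hyp^2\to Y$ and a $C$-biLipschitz homeomorphism $q$ of $\Hyp^2$ such that
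$$d(u(z),f(q(z)))\leq C\quad\text{for all } z\in\Hyp^2,$$
where $C$ depends only on $\delta$, $L_0$, and $c_0$.
\end{thm}

Together with \cite{BK05} this shows that if a hyperbolic group which is not virtually free acts properly and cocompactly on a proper ${\rm CAT}(0)$-space, then this space contains a quasi-isometric area minimizing plane.

Our discs need not be unique, as $Y=\Hyp^2\times[0,1]$ shows. We make no claim about embeddedness or about minimality among surfaces of other topological types. The doubling condition serves only to obtain Proposition~\ref{prop:barrier}, whose conclusion fails without a growth condition, by Ancona's example \cite{Anc94}.

Our use of a growth condition has a precedent in \cite{SW21}. Sidler-Wenger observed that barriers can be constructed without a lower curvature bound on the target if the subset carrying the boundary values has bounded growth. They embed this subset, rather than all of $Y$, rough-isometrically into some $\Hyp^k$ by the theorem of Bonk-Schramm \cite{BS00}, and they combine the embedding with the convex distance functions of $Y$. We likewise need a growth bound only on a subset, the cone over $\Gamma$. There are two main differences.

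First, the barrier in \cite{SW21} is a function on the domain and depends on a fixed parametrization of the boundary values. In Plateau's problem the parametrization is unknown. We therefore build a barrier on the target, as a Poincar\'e series over a net in the cone, and use the growth of the cone to bound the series.

Second, the interior estimates in \cite{BH21} and \cite{SW21} use that the data are quasi-isometric, which is not available for a general Jordan curve. We use instead a Schwarz lemma for minimal discs, proved by Ahlfors' length-area method. It bounds area in the conformal parameter, so we never have to estimate the area inside a ball of $Y$. The final passage to the limit follows the outline of Douglas' treatment \cite{Dou31} of non-rectifiable curves in $\R^n$.

\section{Preliminaries}

\subsection{Notation}

We write $D_r$ for the Euclidean disc of radius $r$ about $0$, and we identify $\Hyp^2$ with $D$ equipped with the hyperbolic metric $d_{\Hyp}$. An arc is a closed, connected, proper subset $I\subset S^1$ with more than one point. The closed half-plane of $\Hyp^2$ whose boundary at infinity is $I$ is denoted by $H(I)$.

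In a metric space, $\bar B(y,r)$ is the closed ball and $N_r(A)$ is the union of the closed $r$-balls centered in $A$. A map $f$ is $(L_0,c_0)$-quasi-isometric if
$$L_0^{-1}d(x,x')-c_0\leq d(f(x),f(x'))\leq L_0\,d(x,x')+c_0$$
for all $x,x'$.

\subsection{${\rm CAT}(0)$-spaces}

Throughout, $Y$ is a proper ${\rm CAT}(0)$-space and $[x,x']$ is the geodesic segment from $x$ to $x'$. We use the following facts from \cite{BH99}. The distance between two geodesics, and the distance to a closed convex set, are convex functions. Alexandrov angles satisfy the triangle inequality, and
\begin{equation}\label{eq:cosine}
d(x,x')^2\geq d(y,x)^2+d(y,x')^2-2\,d(y,x)\,d(y,x')\cos\angle_y(x,x').
\end{equation}

\subsection{Gromov hyperbolicity}

We call $Y$ $\delta$-hyperbolic if all geodesic triangles are $\delta$-slim, and we assume this from now on. Fix $o\in Y$. The Gromov product is
$$(x\mid x')_o=\tfrac12\bigl[d(o,x)+d(o,x')-d(x,x')\bigr].$$
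We refer to \cite[Chapter III.H]{BH99} for its extension to $\bY$, for the stability of quasi-geodesics, and for the facts below.

The space $\overline Y=Y\cup\bY$ is compact and metrizable. If $x_j\to\xi\in\bY$ and $(x_j\mid y_j)_o\to\infty$, for instance if $d(x_j,y_j)$ is bounded, then $y_j\to\xi$. A visual metric on $\bY$ is a metric comparable to $e^{-\varepsilon(\xi\mid\eta)_o}$ for some $\varepsilon>0$. Let $\sigma_\xi$ be the unit speed ray from $o$ to $\xi$. It depends continuously on $\xi$, and
\begin{equation}\label{eq:rays}
d(\sigma_\xi(s),\sigma_\eta(t))=s+t-2\min\{s,t,(\xi\mid\eta)_o\}
\end{equation}
up to an error bounded in terms of $\delta$.

\begin{lem}\label{lem:segments}
Let $x_j,x_j',y_j\in Y$ satisfy $x_j\to\xi\in\bY$, $x_j'\to\xi'\in\bY$, and $d(y_j,[x_j,x_j'])\leq R$. Let $y\in\overline Y$ be an accumulation point of $(y_j)$. If $y\in\bY$ then $y\in\{\xi,\xi'\}$. If $y\in Y$ then $\xi\neq\xi'$ and $y$ is within distance $R$ of a geodesic line from $\xi$ to $\xi'$.
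\end{lem}

\begin{proof}
We may assume that $y_j\to y$. Choose $m_j\in[x_j,x_j']$ with $d(y_j,m_j)\leq R$. If $y\in Y$ then a subsequence of the segments converges to a line from $\xi$ to $\xi'$, and the two ends of a line are distinct. If $y\in\bY$ then $m_j\to y$ and
$$(x_j\mid m_j)_o+(m_j\mid x_j')_o=d(o,m_j)+(x_j\mid x_j')_o\to\infty.$$
One of the two products on the left is therefore unbounded, and so $y=\xi$ or $y=\xi'$.
\end{proof}

\section{Minimal discs in metric spaces}\label{sec:discs}

We work with the Sobolev spaces $W^{1,2}(\Omega,Y)$ of Korevaar-Schoen \cite{KS93}, where $\Omega$ is a round disc. A map $u\in W^{1,2}(\Omega,Y)$ has an almost everywhere defined pull-back tensor $\pi_u$, which is a non-negative symmetric bilinear form on $\R^2$. We set
$$E(u)=\frac12\int_\Omega\operatorname{tr}\pi_u,\qquad\Area(u)=\int_\Omega\sqrt{\det\pi_u}.$$
The map $u$ is conformal if $\pi_u$ is a multiple of the Euclidean inner product almost everywhere. One has $\Area(u)\leq E(u)$, with equality exactly when $u$ is conformal. The energy $E$ is lower semi-continuous under uniform convergence \cite[Theorem 1.6.1]{KS93}, and Sobolev maps with matching traces can be glued \cite[Theorem 1.12.3]{KS93}.

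\begin{defn}
A locally Lipschitz map $u\colon D\to Y$ is area minimizing if $\Area(u|_{D_r})\leq\Area(v)$ whenever $r<1$ and $v\in W^{1,2}(D_r,Y)$ has trace $u|_{\partial D_r}$.
\end{defn}

A map $u\in W^{1,2}(D,Y)$ is harmonic if it minimizes $E$ among the maps with the same trace. By \cite[Theorem 2.4.6]{KS93}, such a map is locally Lipschitz and satisfies
\begin{equation}\label{eq:interior}
\operatorname{Lip}(u|_{D_{1/4}})\leq C\cdot E(u|_{D_{1/2}})^{1/2}
\end{equation}
with a universal constant $C$. Its composition with any convex Lipschitz function on $Y$ is subharmonic, see \cite[Theorem 1.5]{LS20}.

A map $S^1\to S^1$ is weakly monotone if it is a uniform limit of homeomorphisms. We need the solution of Plateau's problem in ${\rm CAT}(0)$-spaces, for which we refer to \cite{Nik79}, \cite{MZ10}, and \cite[Theorem 1.4 and Section 11]{LW17}.

\begin{thm}\label{thm:plateau}
Let $c\colon S^1\to Y$ be injective and Lipschitz. Among all maps in $W^{1,2}(D,Y)$ whose trace is $c\circ\varphi$ for some weakly monotone $\varphi$, there is one which minimizes both energy and area. It is conformal and continuous on $\overline D$.
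\end{thm}

We call such a map a Plateau disc for $c$. It is harmonic and, by gluing, area minimizing. Its composition with an isometry of $\Hyp^2$ is again a Plateau disc. The Schwarz lemma mentioned in the introduction is the following.

\begin{prop}\label{prop:schwarz}
There is $L=L(\delta)$ such that every Plateau disc in $Y$ is $L$-Lipschitz with respect to $d_{\Hyp}$.
\end{prop}

It rests on the well-known linear isoperimetric inequality, whose proof we recall.

\begin{lem}\label{lem:isop}
There is $C_0=C_0(\delta)$ such that every Lipschitz loop in $Y$ of length $\ell$ extends to a Lipschitz disc of area at most $C_0\ell$.
\end{lem}

\begin{proof}
Coning from a point of the loop gives a filling of area at most $\ell^2$. There is $\Lambda=\Lambda(\delta)\geq1$ such that every loop of length greater than $\Lambda$ has a subarc of length at most $\Lambda$ which is longer, by at least $1$, than the distance between its endpoints. Otherwise the loop, traversed periodically, would be a bounded quasi-geodesic line, by the local-to-global principle \cite[Chapter 3]{CDP90}.

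Replacing such a subarc by a geodesic shortens the loop by at least $1$, at the cost of a Lipschitz homotopy of area at most $4\Lambda^2$. After at most $\ell$ steps we reach a loop of length at most $\min\{\Lambda,\ell\}$, which we cone off. Thus $C_0=5\Lambda^2$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:schwarz}]
Let $u$ be a Plateau disc and write $\pi_u=\omega^2\langle\cdot,\cdot\rangle$ with $\omega\geq0$. Put $A(r)=\Area(u|_{D_r})$. For almost every $r$ the loop $u|_{\partial D_r}$ has length $\int_{\partial D_r}\omega$, and $A'(r)=\int_{\partial D_r}\omega^2$. Minimality, Lemma~\ref{lem:isop}, and the Cauchy-Schwarz inequality give
$$A(r)^2\leq C_0^2\Bigl(\int_{\partial D_r}\omega\Bigr)^2\leq 2\pi C_0^2A'(r).$$
If $A(\frac12)>0$ we integrate $A'/A^2$ over $(\frac12,1)$ and find $A(\frac12)\leq4\pi C_0^2$. Since $E(u|_{D_{1/2}})=A(\frac12)$, inequality \eqref{eq:interior} bounds the Lipschitz constant of $u$ on $D_{1/4}$ in terms of $\delta$. The same bound holds for $u\circ g$ for every isometry $g$ of $\Hyp^2$, and the proposition follows.
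\end{proof}

\section{The cone over a doubling curve}

Given a Jordan curve $\Gamma\subset\bY$, let $V\subset Y$ be the union of the rays $\sigma_\xi$ with $\xi\in\Gamma$. We call $V$ the cone over $\Gamma$.

\begin{defn}
A set $A\subset Y$ has exponential growth with constant $\kappa\geq1$ if, for all $y\in Y$ and $r\geq0$, the set $A\cap\bar B(y,r)$ can be covered by at most $\kappa e^{\kappa r}$ closed balls of radius $\kappa$.
\end{defn}

In this case every subset of $N_t(A)$ has exponential growth with a constant depending only on $\kappa$ and $t$.

\begin{prop}\label{prop:growth}
If $\Gamma$ is doubling then $V$ has exponential growth.
\end{prop}

We deduce this from the following counterpart of \cite[Lemma 5.2]{SW21}. There, injective hulls are used in order to apply the Bonk-Schramm theorem to a set which is not geodesic. For a cone, the construction of \cite{BS00} can be carried out directly.

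\begin{lem}\label{lem:embedding}
If $\Gamma$ is doubling then there are $k\geq2$, $\lambda,c>0$, and a map $\psi\colon V\to\Hyp^k$ such that $|d(\psi(x),\psi(x'))-\lambda\,d(x,x')|\leq c$ for all $x,x'\in V$.
\end{lem}

\begin{proof}
Let $\varrho$ be a visual metric with parameter $\varepsilon$ for which $\Gamma$ is doubling, and put $\lambda=\varepsilon/2$. By Assouad's theorem \cite{Ass83} there is a biLipschitz embedding $\iota$ of $(\Gamma,\varrho^{1/2})$ into a round sphere $S^{k-1}=\partial_\infty\Hyp^k$. The round metric is a visual metric with parameter $1$ for the center $0$ of the ball model. Hence $(\iota(\xi)\mid\iota(\eta))_0$ and $\lambda\cdot(\xi\mid\eta)_o$ differ by a bounded amount.

Write each $x\in V$ as $\sigma_\xi(t)$ with $\xi\in\Gamma$, and let $\psi(x)$ be the point at distance $\lambda t$ from $0$ on the ray towards $\iota(\xi)$. The claim follows from \eqref{eq:rays}, applied in $Y$ and in $\Hyp^k$.
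\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
The set $\psi(V\cap\bar B(y,r))$ has diameter at most $2\lambda r+c$. By volume comparison it is covered by at most $Ce^{2(k-1)\lambda r}$ unit balls of $\Hyp^k$, with $C$ independent of $y$ and $r$. The preimage of a unit ball has diameter at most $(2+c)/\lambda$.
\end{proof}

\section{The barrier}

In this section and the next we assume that $V$ has exponential growth with constant $\kappa$. Our goal is:

\begin{prop}\label{prop:barrier}
There is $R_0=R_0(\delta,\kappa)$ with the following property. Every non-empty compact set $S\subset N_2(V)$ is contained in a closed convex set $K$, each point of which is within distance $R_0$ of a geodesic segment with both endpoints in $S$.
\end{prop}

For manifolds of pinched negative curvature this follows from the work of Anderson \cite{And83b} and Bowditch \cite{Bow94}, who use cut-off functions with bounded hessian. As in \cite{SW21}, we have to replace the lower curvature bound by the growth of a subset. All constants in this section depend only on $\delta$ and $\kappa$.

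Fix $x_0\in S$ and let $J$ be the union of the segments from $x_0$ to the points of $S$. Since triangles are slim, segments with endpoints in $J$ lie in $N_\delta(J)$, and segments with endpoints in $V$ lie in $N_\delta(V)$. By convexity of the metric, $J\subset N_{\delta+2}(V)$. So $J$ has exponential growth with some constant $\kappa_1$.

Let $Z$ be a maximal $3\kappa_1$-separated subset of $J$. Then $Z$ is finite, $J\subset N_{3\kappa_1}(Z)$, and a ball of radius $r$ contains at most $\kappa_1e^{\kappa_1r}$ points of $Z$. Put $s=\kappa_1+1$ and define
$$\Phi(y)=\sum_{x\in Z}e^{-s\,d(y,x)}.$$
For a given $y\in Y$ let $p\in Z$ be a nearest point, and write
$$\rho=d(y,p),\qquad d_x=d(y,x),\qquad\ell_x=d(p,x),\qquad\mu_x=e^{-sd_x}/\Phi(y).$$
The numbers $\mu_x$ add up to $1$.

\begin{lem}\label{lem:series}
There is a constant $B\geq1$ such that, for every $y\in Y$,
$$e^{-s\rho}\leq\Phi(y)\leq Be^{-s\rho}\qquad\text{and}\qquad\sum_{x\in Z}\mu_x\ell_x^2\leq B.$$
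\end{lem}

\begin{proof}
Let $x\in Z$ and put $t=3\kappa_1+\delta$, so that $[p,x]\subset N_t(Z)$. By slimness and connectedness, some point $m\in[p,x]$ is within $\delta$ of both $[y,p]$ and $[y,x]$. We have $d(y,m)\geq\rho-t$. A point of $[y,p]$ within $\delta$ of $m$ is therefore within $t+\delta$ of $p$. It follows that $[y,x]$ passes within $t+3\delta$ of $p$, and hence
$$d_x\geq\rho+\ell_x-C_1,\qquad C_1=2t+6\delta.$$
Grouping the points of $Z$ by the integer part of $\ell_x$ we obtain
$$\sum_{x\in Z}(1+\ell_x^2)\,e^{-s(d_x-\rho)}\leq\sum_{i=0}^\infty\kappa_1e^{\kappa_1(i+1)}\bigl(1+(i+1)^2\bigr)e^{-s(i-C_1)}=:B.$$
The series converges because $s>\kappa_1$. Together with the trivial bound $\Phi(y)\geq e^{-s\rho}$, this gives both assertions.
\end{proof}

\begin{lem}\label{lem:minimum}
Let $\sigma$ be a unit speed geodesic defined near $0$, and suppose that $\Phi\circ\sigma$ has a local minimum at $0$. Then $y=\sigma(0)$ satisfies $\rho\leq4(s+1)B^2$.
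\end{lem}

\begin{proof}
We may assume that $\rho\geq1$. For $x\in Z$ let $\alpha_x$ be the angle at $y$ between $[y,x]$ and the forward direction of $\sigma$, and put $a_x=\cos\alpha_x$. The angle between $[y,x]$ and the backward direction is at least $\pi-\alpha_x$. So \eqref{eq:cosine} gives, for small $t$ of either sign,
$$d(\sigma(t),x)\geq\bar d_x(t):=\bigl(d_x^2-2t\,d_xa_x+t^2\bigr)^{1/2}.$$
The function $\Psi(t)=\sum_xe^{-s\bar d_x(t)}$ is smooth near $0$ and satisfies $\Psi(t)\geq\Phi(\sigma(t))\geq\Phi(y)=\Psi(0)$. Hence $\Psi'(0)=0$ and $\Psi''(0)\geq0$. Since $\bar d_x'(0)=-a_x$ and $\bar d_x''(0)=(1-a_x^2)/d_x$, this means that
$$\sum_x\mu_xa_x=0\qquad\text{and}\qquad\sum_x\mu_x\frac{1-a_x^2}{d_x}\leq s\sum_x\mu_xa_x^2.$$
Using $d_x\geq1$ and then the first of these relations, we get
\begin{equation}\label{eq:variance}
\sum_x\frac{\mu_x}{d_x}\leq(s+1)\sum_x\mu_xa_x^2\leq(s+1)\sum_x\mu_x(a_x-a_p)^2.
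\end{equation}

Let $\theta=\angle_y(x,p)$. By \eqref{eq:cosine} we have $\ell_x^2\geq4\rho^2\sin^2(\theta/2)$, and so
$$|a_x-a_p|\leq|\alpha_x-\alpha_p|\leq\theta\leq2\ell_x/\rho.$$
By Lemma~\ref{lem:series}, the right-hand side of \eqref{eq:variance} is thus at most $4(s+1)B/\rho^2$. The left-hand side is at least $\mu_p/\rho\geq1/(B\rho)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Put $\rho_0=4(s+1)B^2+3\kappa_1$ and $K=\{\Phi\geq e^{-s\rho_0}\}$. This set is closed and contains $N_{\rho_0}(Z)$, hence also $S$. If a segment with endpoints in $K$ left $K$, then $\Phi$ would attain its minimum on this segment at an interior point outside $K$. At that point $\rho>\rho_0$, contrary to Lemma~\ref{lem:minimum}. So $K$ is convex. By Lemma~\ref{lem:series}, we have $K\subset N_{R_0}(Z)\subset N_{R_0}(J)$ with $R_0=\rho_0+\log B$.
\end{proof}

\section{Distance between minimal discs and geodesics}

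We now combine the barrier with the Schwarz lemma. It is essential that the resulting estimate does not depend on the length of the boundary curve or on its parametrization.

\begin{prop}\label{prop:trapping}
There is $R=R(\delta,\kappa)$ such that the following holds for every Plateau disc $u$ with $u(S^1)\subset N_2(V)$. If $I$ is an arc and $z\in H(I)$ then there exist $x,x'\in u(I)$ with
$$d(u(z),[x,x'])\leq R.$$
\end{prop}

As in \cite{BH21} and \cite{SW21}, the proof consists in bounding a supremum in terms of itself.

\begin{proof}
Let $K$ be the convex set which Proposition~\ref{prop:barrier} associates with $S=u(I)$, and let $h=d(u(\cdot),K)$. This function is continuous on $\overline D$, subharmonic in $D$, and zero on $I$. By Proposition~\ref{prop:schwarz}, it is $L$-Lipschitz with respect to $d_{\Hyp}$.

Identify $D$ conformally with the strip $\{a+ib:0<b<\pi\}$ in such a way that the interior of $I$ becomes the line $b=\pi$. Then $H(I)=\{b\geq\pi/2\}$. Let $M<\infty$ be the supremum of $h$ on the line $b=\pi/2$. Each point of the line $b=\pi/4$ has hyperbolic distance $\log\cot(\pi/8)<1$ from the line $b=\pi/2$, so $h\leq M+L$ there. The maximum principle for bounded subharmonic functions on a strip yields
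$$h(a+ib)\leq(M+L)\cdot\frac{4(\pi-b)}{3\pi}\qquad\text{for }\frac\pi4\leq b\leq\pi.$$
Thus $h\leq\frac23(M+L)$ on $H(I)$. In particular $M\leq\frac23(M+L)$, that is, $M\leq2L$. Hence $h\leq2L$ on $H(I)$, and we may take $R=2L+R_0$.
\end{proof}

\section{Proof of the main theorems}

In view of Proposition~\ref{prop:growth}, Theorem~\ref{thm:main} is contained in the following statement.

\begin{prop}\label{prop:existence}
Let $\gamma\colon S^1\to\Gamma\subset\bY$ be a homeomorphism, and suppose that the cone $V$ over $\Gamma$ has exponential growth with constant $\kappa$. Then there exist a conformal, area minimizing, $L$-Lipschitz map $u\colon\Hyp^2\to Y$ and an orientation preserving homeomorphism $\varphi$ of $S^1$ such that:
\begin{enumerate}
\item[(i)] $u$ and $\gamma\circ\varphi$ together define a continuous map $\overline D\to\overline Y$;
\item[(ii)] if $I$ is an arc and $z\in H(I)$ then $u(z)$ is within distance $R$ of a geodesic line with both ends in $\gamma(\varphi(I))$.
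\end{enumerate}
The constants $L$ and $R$ depend only on $\delta$ and $\kappa$.
\end{prop}

We approximate $\Gamma$ by loops in $Y$ and make them injective by the classical device of adding two small coordinates. Let $Q$ be the closed Euclidean unit disc, let $\hat Y=Y\times Q$, and identify $Y$ with $Y\times\{0\}$. The space $\hat Y$ is proper and ${\rm CAT}(0)$, and it is hyperbolic with a constant depending only on $\delta$. Its boundary at infinity is $\bY$, and the cone over $\Gamma$ is still $V$. Let $L$ and $R$ be the constants of Propositions~\ref{prop:schwarz} and \ref{prop:trapping} for $\hat Y$.

For $j\geq1$ choose a Lipschitz loop $c_j'\colon S^1\to Y$ within distance $1$ of the continuous loop $\zeta\mapsto\sigma_{\gamma(\zeta)}(j)$, and set
$$c_j(\zeta)=(c_j'(\zeta),\zeta/j)\in\hat Y.$$
Then $c_j$ is injective and Lipschitz, and its image lies in $N_2(V)$. Moreover, $c_j(\zeta_j)\to\gamma(\zeta)$ whenever $\zeta_j\to\zeta$.

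Let $u_j$ be a Plateau disc for $c_j$, with $u_j|_{S^1}=c_j\circ\varphi_j$. After composing with an isometry of $\Hyp^2$, we may assume that $\varphi_j$ preserves orientation and fixes the three cube roots of unity. It then lifts to a non-decreasing function $\tilde\varphi_j\colon\R\to\R$ fixing all multiples of $2\pi/3$. By Helly's theorem we may assume that $\tilde\varphi_j$ converges pointwise to a non-decreasing function $\tilde\varphi$.

\begin{lem}\label{lem:limits}
Let $j$ run through a subsequence, let $I_j$ be arcs, and let $z_j\in D$ be points with $\sup_jd_{\Hyp}(z_j,H(I_j))<\infty$. Suppose that the sets $\varphi_j(I_j)$ accumulate only on a closed set $P\subset S^1$. Then every accumulation point of $u_j(z_j)$ in $\bY$ belongs to $\gamma(P)$. If $P$ is a single point then $u_j(z_j)\to\gamma(P)$.
\end{lem}

\begin{proof}
By Propositions~\ref{prop:schwarz} and \ref{prop:trapping}, the point $u_j(z_j)$ is at bounded distance from a segment $[x_j,x_j']$ with $x_j,x_j'\in c_j(\varphi_j(I_j))$. The sequences $(x_j)$ and $(x_j')$ accumulate only on $\gamma(P)$. Now apply Lemma~\ref{lem:segments} along subsequences on which both converge.
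\end{proof}

\begin{lem}\label{lem:homeo}
The sequence $u_j(0)$ is bounded, and $\tilde\varphi$ is strictly increasing and continuous.
\end{lem}

\begin{proof}
The cube roots of unity divide $S^1$ into three arcs $I^0,I^1,I^2$, and $\varphi_j(I^k)=I^k$. By Lemma~\ref{lem:limits}, an accumulation point of $u_j(0)$ in $\bY$ would lie in $\gamma(I^0)\cap\gamma(I^1)\cap\gamma(I^2)$, which is empty. So $u_j(0)$ is bounded.

If $\tilde\varphi$ were constant on a non-degenerate interval then, for the corresponding arc $I$, the sets $\varphi_j(I)$ would converge to a point. By Lemma~\ref{lem:limits}, $u_j(0)$ would converge to a point of $\bY$, which we have just excluded.

Suppose that $\tilde\varphi$ has distinct one-sided limits $b^-<b^+$ at some $t\in\R$. The normalization gives $b^+-b^-\leq4\pi/3$, and so $\gamma(e^{ib^-})\neq\gamma(e^{ib^+})$. For $m\geq2$ put
$$I_m^\pm=\{e^{i(t\pm\tau)}:1/m\leq\tau\leq2/m\},\qquad z_m=(1-1/m)e^{it}.$$
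The hyperbolic distances from $z_m$ to $H(I_m^-)$ and to $H(I_m^+)$ are bounded independently of $m$. By pointwise convergence and monotonicity, there is a subsequence $j_m$ such that $\varphi_{j_m}(I_m^\pm)$ converges to the point $e^{ib^\pm}$ for both signs. Lemma~\ref{lem:limits} now shows that $u_{j_m}(z_m)$ converges both to $\gamma(e^{ib^-})$ and to $\gamma(e^{ib^+})$. This is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
By Lemma~\ref{lem:homeo}, $\tilde\varphi$ is the lift of a homeomorphism $\varphi$ of $S^1$. By monotonicity, $\varphi_j\to\varphi$ uniformly. The maps $u_j$ are $L$-Lipschitz and bounded at $0$, so after passing to a subsequence they converge locally uniformly on $D$ to an $L$-Lipschitz map $u$. The maximum principle, applied to the distance from the convex set $Y\times\{|w|\leq1/j\}$, shows that $u_j$ takes values in this set. Hence $u(D)\subset Y$.

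Property (ii) follows from Proposition~\ref{prop:trapping} and Lemma~\ref{lem:segments}, since the projection of a line in $\hat Y$ is a line in $Y$ with the same ends. To prove (i), let $z_m\in D$ converge to $\zeta\in S^1$. For large $m$ there are arcs $I_m$ which shrink to $\zeta$ and satisfy $z_m\in H(I_m)$. Choose a subsequence $j_m$ with $d(u_{j_m}(z_m),u(z_m))\leq1$. The sets $\varphi_{j_m}(I_m)$ converge to $\varphi(\zeta)$, so Lemma~\ref{lem:limits} gives $u_{j_m}(z_m)\to\gamma(\varphi(\zeta))$. Thus $u(z_m)\to\gamma(\varphi(\zeta))$ as well.

Finally, let $r<1$ and let $v\in W^{1,2}(D_r,Y)$ have trace $u|_{\partial D_r}$. The loops $u|_{\partial D_r}$ and $u_j|_{\partial D_r}$ are uniformly Lipschitz, and the distance between them tends to zero uniformly. By convexity of the metric, the geodesic homotopy between them is Lipschitz and has area $\varepsilon_j\to0$. Gluing this homotopy to a rescaled copy of $v$ yields a competitor for $u_j|_{D_r}$. Since $u_j$ is conformal and area minimizing, we obtain
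$$E(u|_{D_r})\leq\liminf_{j\to\infty}E(u_j|_{D_r})=\liminf_{j\to\infty}\Area(u_j|_{D_r})\leq\Area(v).$$
The choice $v=u|_{D_r}$ shows that $u$ is conformal. For general $v$, the inequality then says that $u$ is area minimizing.
\end{proof}

The last inequality also gives $E(u|_{D_r})\leq E(v)$, so $u$ is harmonic on every $D_r$. If $Y$ is a Riemannian manifold then $u$ is therefore smooth, and a non-constant conformal harmonic map is a branched minimal immersion. This proves Corollary~\ref{cor:pinched}.

It remains to prove Theorem~\ref{thm:qi}. We pass between boundary maps and quasi-isometries by means of centers of ideal triangles, as in \cite{Pau96}.

\begin{proof}[Proof of Theorem~\ref{thm:qi}]
The letter $C$ denotes constants depending only on $\delta$, $L_0$, and $c_0$. The map $f$ induces a homeomorphism $\gamma$ from $S^1$ onto a Jordan curve $\Gamma\subset\bY$. Take $o=f(0)$. By the stability of quasi-geodesics, $V\subset N_C(f(\Hyp^2))$. The set $f^{-1}(\bar B(y,r))$ has diameter at most $L_0(2r+c_0)$, so it is covered by at most $Ce^{2L_0r}$ unit balls. Hence $f(\Hyp^2)$ and $V$ have exponential growth with constant $C$.

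Let $u$ and $\varphi$ be given by Proposition~\ref{prop:existence}. Property (ii) and the stability of quasi-geodesics imply that
\begin{equation}\label{eq:halfplanes}
u(H(I))\subset N_C\bigl(f(H(\varphi(I)))\bigr)\qquad\text{for every arc } I.
\end{equation}

Let $\tau$ be a triple of distinct points of $S^1$, let $I^0,I^1,I^2$ be the arcs between them, and let $m(\tau)$ be the center of the ideal triangle with vertices $\tau$. This point is within distance $1$ of each $H(I^k)$. By \eqref{eq:halfplanes} there are points $w_k\in H(\varphi(I^k))$ with $d(u(m(\tau)),f(w_k))\leq C$. Since $f$ is quasi-isometric, $w_0$ is within distance $C$ of all three half-planes $H(\varphi(I^k))$. These half-planes have no common point at infinity, and all ideal triangles are congruent, so $d_{\Hyp}(w_0,m(\varphi(\tau)))\leq C$. Therefore
\begin{equation}\label{eq:centers}
d\bigl(u(m(\tau)),f(m(\varphi(\tau)))\bigr)\leq C.
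\end{equation}
As $u$ is $L$-Lipschitz, it follows that for any two triples
$$d_{\Hyp}\bigl(m(\varphi(\tau)),m(\varphi(\tau'))\bigr)\leq C\cdot\bigl(1+d_{\Hyp}(m(\tau),m(\tau'))\bigr).$$

Use the upper half-plane model in domain and range, normalized so that $\varphi(\infty)=\infty$. The triple $(x,x+t,\infty)$ has center $x+te^{i\pi/3}$. Apply the last inequality to the triples $(x-t,x,\infty)$ and $(x,x+t,\infty)$, whose centers are a fixed distance apart. The hyperbolic distance between two points bounds the logarithm of the ratio of their heights, so we get
$$C^{-1}\leq\frac{\varphi(x+t)-\varphi(x)}{\varphi(x)-\varphi(x-t)}\leq C\qquad\text{for all } x\in\R,\ t>0.$$
Thus $\varphi$ is quasisymmetric, and its Beurling-Ahlfors extension $q$ is a $C$-biLipschitz homeomorphism of $\Hyp^2$, see \cite[Chapter IV]{Ahl66}.

By the stability of quasi-geodesics, $q(m(\tau))$ is within distance $C$ of the three sides of the ideal triangle $\varphi(\tau)$, and hence within distance $C$ of $m(\varphi(\tau))$. Every point of $\Hyp^2$ is of the form $m(\tau)$. So \eqref{eq:centers} gives $d(u(z),f(q(z)))\leq C$ for all $z\in\Hyp^2$.
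\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahl66} L.~V. Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem{Anc94} A.~Ancona, Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature, \emph{Rev. Mat. Iberoamericana} 10 (1994), 189--220.

\bibitem{And82} M.~T. Anderson, Complete minimal varieties in hyperbolic space, \emph{Invent. Math.} 69 (1982), 477--494.

\bibitem{And83a} M.~T. Anderson, Complete minimal hypersurfaces in hyperbolic $n$-manifolds, \emph{Comment. Math. Helv.} 58 (1983), 264--290.

\bibitem{And83b} M.~T. Anderson, The Dirichlet problem at infinity for manifolds of negative curvature, \emph{J. Differential Geom.} 18 (1983), 701--721.

\bibitem{Ass83} P.~Assouad, Plongements lipschitziens dans $\R^n$, \emph{Bull. Soc. Math. France} 111 (1983), 429--448.

\bibitem{BL96} V.~Bangert and U.~Lang, Trapping quasiminimizing submanifolds in spaces of negative curvature, \emph{Comment. Math. Helv.} 71 (1996), 122--143.

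\bibitem{BH21} Y.~Benoist and D.~Hulin, Harmonic quasi-isometric maps II: negatively curved manifolds, \emph{J. Eur. Math. Soc.} 23 (2021), 2861--2911.

\bibitem{BK05} M.~Bonk and B.~Kleiner, Quasi-hyperbolic planes in hyperbolic groups, \emph{Proc. Amer. Math. Soc.} 133 (2005), 2491--2494.

\bibitem{BS00} M.~Bonk and O.~Schramm, Embeddings of Gromov hyperbolic spaces, \emph{Geom. Funct. Anal.} 10 (2000), 266--306.

\bibitem{Bow94} B.~H. Bowditch, Some results on the geometry of convex hulls in manifolds of pinched negative curvature, \emph{Comment. Math. Helv.} 69 (1994), 49--81.

\bibitem{BH99} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CHR18} J.-B. Casteras, I.~Holopainen, and J.~B. Ripoll, Convexity at infinity in Cartan-Hadamard manifolds and applications to the asymptotic Dirichlet and Plateau problems, \emph{Math. Z.} 290 (2018), 221--250.

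\bibitem{CDP90} M.~Coornaert, T.~Delzant, and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{Dou31} J.~Douglas, Solution of the problem of Plateau, \emph{Trans. Amer. Math. Soc.} 33 (1931), 263--321.

\bibitem{Gab97} D.~Gabai, On the geometric and topological rigidity of hyperbolic 3-manifolds, \emph{J. Amer. Math. Soc.} 10 (1997), 37--74.

\bibitem{KS93} N.~J. Korevaar and R.~M. Schoen, Sobolev spaces and harmonic maps for metric space targets, \emph{Comm. Anal. Geom.} 1 (1993), 561--659.

\bibitem{Lan03} U.~Lang, The asymptotic Plateau problem in Gromov hyperbolic manifolds, \emph{Calc. Var. Partial Differential Equations} 16 (2003), 31--46.

\bibitem{LS20} A.~Lytchak and S.~Stadler, Improvements of upper curvature bounds, \emph{Trans. Amer. Math. Soc.} 373 (2020), 7153--7166.

\bibitem{LW17} A.~Lytchak and S.~Wenger, Area minimizing discs in metric spaces, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 1123--1182.

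\bibitem{MZ10} C.~Mese and P.~R. Zulkowski, The Plateau problem in Alexandrov spaces, \emph{J. Differential Geom.} 85 (2010), 315--356.

\bibitem{Nik79} I.~G. Nikolaev, Solution of the Plateau problem in spaces of curvature at most $K$, \emph{Sibirsk. Mat. Zh.} 20 (1979), 345--353.

\bibitem{Pau96} F.~Paulin, Un groupe hyperbolique est d\'etermin\'e par son bord, \emph{J. London Math. Soc.} 54 (1996), 50--74.

\bibitem{RT17} J.~Ripoll and F.~Tomi, Complete minimal discs in Hadamard manifolds, \emph{Adv. Calc. Var.} 10 (2017), 315--330.

\bibitem{SW21} H.~Sidler and S.~Wenger, Harmonic quasi-isometric maps into Gromov hyperbolic ${\rm CAT}(0)$-spaces, \emph{J. Differential Geom.} 118 (2021), 555--572; arXiv:1804.06286.

\bibitem{Som04} T.~Soma, Existence of least area planes in hyperbolic 3-space with co-compact metric, \emph{Topology} 43 (2004), 705--716.

\bibitem{Som05} T.~Soma, Least area planes in Gromov hyperbolic 3-spaces with co-compact metric, \emph{Geom. Dedicata} 112 (2005), 123--128.

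\end{thebibliography}

\end{document}
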